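\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Omd}{\Omega^\dagger}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Density of states and Bloch waves for rough potentials]
{Density of states and the regularity threshold for nearly free Bloch waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a periodic Schr\"odinger operator in $\R^d$ with a smooth potential, most
high-energy Bloch functions are close to plane waves. We prove that for almost
every potential of class $C^s$, $-1<s<d/2-2$, most of them are instead
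asymptotically orthogonal to all plane waves. For $d=3$ this exponent is sharp.
Indeed, we prove closeness to plane waves, together with the sharp lower bound
on the density of states at all large energies, for all potentials in $H^s$,
where $s>-1/2$ if $d=2,3$ and $s>d^2-3$ if $d\geqslant4$.
\end{abstract}

\maketitle

\section{Introduction}

Consider the operator $H=-\Delta+V$ in $L_2(\R^d)$, $d\geqslant2$, where $V$ is
real and periodic with respect to an arbitrary lattice. Its \emph{integrated
density of states} $N(\la)$ counts the states below the energy $\la$ per unit
volume, and $g:=dN/d\la$ is the \emph{density of states}. For $V=0$ the latter
equals
\[
g_0(\la)=\tfrac12(2\pi)^{-d}\omega_d\la^{(d-2)/2},
\]
where $\omega_d$ is the area of the unit sphere. Morozov, Parnovski and
Pchelintseva \cite{MPP} proved for $V\in C^\infty$ that, in the sense of measures,
\begin{equation}\label{bound}
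g(\la)\geqslant g_0(\la)\big(1-o(1)\big),\qquad \la\to\infty.
\end{equation}
This is a quantitative form of the Bethe--Sommerfeld conjecture on the
finiteness of the number of spectral gaps; see \cite{P}, \cite{V}.

Behind \eqref{bound} stands the nearly free electron picture: at high energy
most Bloch functions are small perturbations of single plane waves. One number
records whether this is so. Take the largest squared Fourier coefficient of a
normalized Bloch function, and let $M_J$ be its average over the quasimomentum
and over the first $J$ bands. The picture says that $M_J\to1$. We ask how much
regularity of $V$ this picture, and the bound \eqref{bound}, require.

Several sufficient conditions are known. Veliev \cite{V} obtained asymptotics of
Bloch functions and of the area of the isoenergetic surface in every dimension
for $V\in H^s$ with $s\geqslant\frac{3d-1}2(3^d+d+2)+\frac14d3^d+d+6$. His
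earlier work, described in \cite{V}, treats $V\in L_2$ for $d=2$. For $d=2,3$
see also Feldman, Kn\"orrer and Trubowitz \cite{FKT}, and especially Karpeshina
\cite{K1}, \cite{K2}, whose perturbation theory covers a wide class of singular
potentials, with Coulomb and stronger singularities. We know of no earlier
result showing that a continuous potential can destroy the picture.

Our main result is that this does happen, and is typical below the exponent
$d/2-2$. More precisely, we prove the following.
\begin{itemize}
\item If $d\geqslant3$ and $-1<s<d/2-2$, then $M_J\to0$ for almost every
$V\in C^s$. In particular, for $d>2m+4$ the picture fails for arbitrarily small
potentials of class $C^m$.
\item If $V\in H^s$, where $s>-1/2$ for $d=2,3$ and $s>d^2-3$ for
$d\geqslant4$, then $M_J\to1$ and \eqref{bound} holds.
\end{itemize}
Thus in dimension three there is a transition from $M_J\to1$ to $M_J\to0$
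exactly at $s=-1/2$. In high dimensions the regularity needed grows at least
linearly and at most quadratically in $d$. It also follows that for
$d\geqslant5$ one cannot reach the Bethe--Sommerfeld conjecture for all
continuous potentials by showing that most Bloch functions are perturbed plane
waves.

The second statement contains the theorem of \cite{MPP}, and its proof does not
rely on \cite{P}. For $d\leqslant3$ its plane wave part overlaps substantially
with \cite{K1}, \cite{K2}, \cite{V}; we give a different and short proof, valid
for all of $H^s$ and all lattices. We do not determine the exact threshold when
$d\ne3$. Nor do we claim that \eqref{bound} itself fails below the threshold.

The negative result is suggested by the counting of resonances for long-range
random hopping, as in Levitov \cite{L}; compare Aizenman and Warzel \cite{AW}.
Here the same Fourier coefficient occurs in infinitely many matrix entries, and
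the deterministic part of the potential is arbitrary. We handle both features
by a positivity argument for a Gram matrix. In the positive result we follow
\cite{V}, \cite{P}, \cite{MPP} in moving an isolated eigenvalue along a ray. To
isolate it for rough $V$ we cut the momentum space into finitely many cones and
use spectral averaging (see e.g.\ \cite{CH}) in each of them. The negative
result is proved in Section~\ref{s:neg}, which is independent of
Sections~\ref{s:low}--\ref{s:pos}.

\section{Preliminaries}

Let $\Gamma$ be the lattice dual to the lattice of periods, and $\Omd$ the
Brillouin zone. Potentials are distributions
$V=\sum_{n\in\Gamma}V_ne^{i\lu n,x\ru}$ with $V_{-n}=\overline{V_n}$. We write
$H^s$ and $C^s=B^s_{\infty,\infty}$ for the periodic Sobolev and
H\"older--Zygmund spaces. For $k\in\R^d$ the fibre operator acts in
$\ell_2(\Gamma)$ and has the matrix
\[
H(k)_{mn}=|n+k|^2\de_{mn}+V_{m-n}.
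\]
The standard basis is denoted by $\de_n$, multiplication by $n+k$ is denoted by
$D(k)$, and $H_0(k):=D(k)^2$. For $n\in\Gamma$ the operators $H(k+n)$ and
$H(k)$ are equivalent by a shift.

All our potentials satisfy, for every $\alpha>0$ and uniformly in $k$,
\begin{equation}\label{form}
|\lu Vu,u\ru|\leqslant\alpha\|D(k)u\|^2+C_\alpha\|u\|^2,
\end{equation}
and $H(k)$ is defined by its quadratic form. If $V\in C^s$ with $s>-1$, this
holds because $V-V_0$ is the divergence of a bounded field. If $V\in H^{-1/2}$
and $d\leqslant3$, it holds because $H^1\cdot H^1\subset W^{1,3/2}\subset
H^{1/2}$ and trigonometric polynomials are dense in $H^{-1/2}$.

Let $\la_1(k)\leqslant\la_2(k)\leqslant\dots$ be the eigenvalues of $H(k)$, and
$\psi_j(k)$ any orthonormal eigenbasis, measurable in $k$. Then (see \cite{RS})
\[
N(\la)=(2\pi)^{-d}\int_{\Omd}\#\{j:\la_j(k)<\la\}\,dk,
\]
and we put
\[
M_J:=\frac1{J\vol\Omd}\sum_{j\leqslant J}\int_{\Omd}
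\max_{n}|\psi_j(k)_n|^2\,dk.
\]
By \eqref{form}, the min-max principle and the Hellmann--Feynman formula, as
$j\to\infty$ we have, uniformly in $k$,
\begin{equation}\label{basic}
\begin{gathered}
\la_j\sim C_\Gamma j^{2/d},\qquad
\|D(k)\psi_j\|^2\leqslant(1+o(1))\la_j,\\
|\nabla\la_j|\leqslant(2+o(1))\sqrt{\la_j},
\end{gathered}
\end{equation}
the last in the sense of Lipschitz functions.

Let $0<\alpha<1/2$. We call $\xi\in\R^d$ \emph{$\alpha$-regular} if $H(\xi)$ has
a simple eigenvalue $F(\xi)$ whose normalized eigenvector $\psi$ satisfies
$|\lu\psi,\de_0\ru|^2>1-\alpha$. The corresponding Bloch function is then close
to $e^{i\lu\xi,x\ru}$. Such an eigenvalue is unique, the $\alpha$-regular points
form an open set, and $F$ is analytic there.

\begin{thm}\label{t:pos}
Let $V\in H^s$, where $s>-1/2$ if $d\in\{2,3\}$ and $s>d^2-3$ if
$d\geqslant4$. As $\la\to\infty$ the following holds.

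(i) $N(\la+\ep)-N(\la)\geqslant\ep g_0(\la)(1-o(1))$, uniformly in $\ep>0$.

(ii) For every $\alpha$, all rays from the origin, except for a set of
directions of measure $o(1)$, contain an $\alpha$-regular point $\xi$ with
$F(\xi)=\la$ and $\big||\xi|-\sqrt\la\big|\leqslant1$.

Moreover, $M_J\to1$ as $J\to\infty$.
\end{thm}

Now let $d\geqslant3$ and $d/2-1<\beta<d-2$. Put
\begin{equation}\label{noise}
W:=\sum_{n\in\Gamma\setminus\{0\}}|n|^{-\beta}z_ne^{i\lu n,x\ru},
\qquad z_{-n}=\overline{z_n},
\end{equation}
where the real and imaginary parts of the $z_n$ are uniformly distributed on
$[-1,1]$ and independent apart from this symmetry. By the Salem--Zygmund
inequality \cite[Ch.~6]{Kah}, the Littlewood--Paley block of $W$ at frequency
$2^j$ is almost surely $O(j^{1/2}2^{j(d/2-\beta)})$ in the uniform norm. Hence
almost surely $W\in C^s$ for all $s<\beta-d/2$.

\begin{thm}\label{t:neg}
Let $V$ be any potential satisfying \eqref{form}, let $k\in\R^d$, and let
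$\gamma<(d-2-\beta)/(2d)$. Almost surely the following is true for the
potential $V+W$: for every $a\in(0,1)$ and every orthonormal eigenbasis,
\begin{equation}\label{deloc}
\#\big\{j\leqslant J:\ \max_n|\psi_j(k)_n|^2\geqslant a\big\}=O(J^{1-\gamma}).
\end{equation}
Consequently $M_J\to0$ almost surely.
\end{thm}

A property holds for \emph{almost every} element of a Banach space if there is a
probability measure which gives full mass to every translate of the set where
it holds (prevalence, \cite{HSY}). Such a set is dense. Choosing
$\beta\in(s+d/2,d-2)$ in Theorem~\ref{t:neg}, and using $C^s\subset H^{s'}$ for
$s'<s$ in Theorem~\ref{t:pos}, we obtain

\begin{cor}
If $d\geqslant3$ and $-1<s<d/2-2$, then $M_J\to0$ for almost every $V\in C^s$.
If $d=3$ and $s>d/2-2$, then $M_J\to1$ for every $V\in C^s$.
\end{cor}

We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ if $a\ll b\ll a$. Constants may
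depend on $d$, $\Gamma$, $s$ and $V$, and $c$ stands for small positive
constants. The Hilbert--Schmidt norm is $\|\cdot\|_2$. In
Sections~\ref{s:low}--\ref{s:pos} the potential is as in Theorem~\ref{t:pos},
and we subtract its mean, so that $V_0=0$. We put
\[
\la=\rho^2,\qquad e(\xi):=|\xi|^2-\la,\qquad
\theta:=1/\log\rho,\qquad \eta:=\theta\rho^{2-d}.
\]
Thus $\eta$ is slightly smaller than the mean distance between eigenvalues of
$H(k)$ near $\la$. The next two sections prove the following statement.

\begin{prop}\label{p:key}
For large $\rho$ there are a function $f(\xi)=|\xi|^2+\phi(\xi)$, where
$|\phi|\leqslant1$ and $\phi$ has Lipschitz constant $O(\rho^{-c})$, and a set
$\mathcal E\subset\Omd$ of volume $O(\rho^{-c})$, with the following property.
Suppose that $\xi\in(\Omd\setminus\mathcal E)+\Gamma$ and
\begin{equation}\label{simple}
|f(\xi)-\la|\leqslant\eta,\qquad
|f(\xi+n)-\la|>30\eta\quad\text{for all } n\in\Gamma\setminus\{0\}.
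\end{equation}
Then $H(\xi)$ has exactly one eigenvalue, counted with multiplicity, within
$20\eta$ of $\la$. It lies within $2\eta$ of $\la$, and its normalized
eigenvector satisfies $|\lu\psi,\de_0\ru|=1-o(1)$, uniformly in $\xi$.
\end{prop}

\section{Fibre operators in dimensions two and three}\label{s:low}

Let $d\in\{2,3\}$. We may assume that $\sigma:=s+1/2\in(0,1/4]$. In this
section $a\lesssim b$ means $a\ll b\log^C\rho$ for some $C$. Let
$K:=\rho^{1/100}$, and let $U$ be the part of $V$ with frequencies
$|n|\leqslant K$. Then
\[
\sum|U_n|^2\ll K,\qquad v:=\sum|U_n|\ll K^2.
\]

Choose an orthonormal frame $y_1,\dots,y_d$ so that every vector
$\nu=y_i\pm y_j$, $i\ne j$, makes an angle at least $K^{-3}$ with every line
$\R n$, where $n\in\Gamma$ and $0<|n|\leqslant K$. A random frame fails with
probability $O(K^{d-3(d-1)})=o(1)$, so this is possible. Split the points of
$\Gamma$ with $\rho/2\leqslant|n|\leqslant2\rho$ into $2d$ \emph{sectors},
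according to which coordinate is largest in modulus and to its sign. Each
sector $X$ has a direction $y\in\{\pm y_i\}$ with $\lu n,y\ru\geqslant\rho/4$ on
$X$. The remaining points of $\Gamma$ form one more piece. Let $\Sigma$ be the
union of the hyperplanes $\nu^\perp$ and the spheres of radii $\rho/2$ and
$2\rho$.

Delete from the matrix of $U$ all entries joining different pieces, and call the
result $U'$. Put $H'(k):=H_0(k)+U'$, and let $H_X(k)$ be its block on a sector
$X$. Clearly $\|U'\|\leqslant v$. We set $w_h:=(e^2+h^2)^{1/2}$ and $w:=w_\eta$.
These functions, evaluated at $n+k$, also denote diagonal operators. Finally,
$\mathcal K$ is the $1$-neighbourhood of $\Omd$.

\begin{lem}\label{l:HS}
We have
\begin{gather*}
\int_{\mathcal K}\|w^{-1/2}U'w^{-1/2}\|_2^2\,dk\lesssim1,\\
\int_{\Omd}\|w^{-1/2}(V-U')w^{-1/2}\|_2^2\,dk\lesssim K^{-2\sigma}.
\end{gather*}
\end{lem}

\begin{proof}
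We first show that for $n\in\Gamma\setminus\{0\}$
\begin{equation}\label{In}
I(n):=\int_{\R^d}\frac{d\xi}{w(\xi)w(\xi+n)}\ll\frac{\log^2(\rho+|n|)}{|n|}.
\end{equation}
For $|\xi|\geqslant2(\rho+|n|)$ the integrand is $O(|\xi|^{-4})$, which is
sufficient. Elsewhere let $t$ be the coordinate along $n$ and $r$ the distance
to the axis $\R n$. The map $(t,r)\mapsto(e(\xi),e(\xi+n))=:(e,e')$ is injective
with Jacobian $4r|n|$. So the volume element is a constant times
$r^{d-3}|n|^{-1}de\,de'$ times the angular measure. This proves \eqref{In} for
$d=3$, and for the region $r\geqslant1$ if $d=2$. On each line
$r=\mathrm{const}\leqslant1$ in the plane, the integrals of $w^{-2}$ and of
$w^{-1}$ are $O(\rho^{-1}\log\rho)$. If $|n|\leqslant4\rho$ we apply the
Cauchy--Schwarz inequality on the line. If $|n|>4\rho$, one of the two weights
is $\gg|n|^2$. This completes the proof of \eqref{In}.

The entries with frequency $n$ contribute $O(|V_n|^2I(n))$ to the integrals in
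the lemma. This gives the first bound, and the second one for $V-U$.

For $U-U'$ we have $|n|\leqslant K$, and the integral \eqref{In} is restricted
to points within $2K$ of $\Sigma$ with $\rho/3\leqslant|\xi|\leqslant3\rho$.
Suppose that $\xi$ is near one of the spheres, or that
$|\lu\xi,n\ru|\geqslant\rho^{9/10}$. Then one of the weights is
$\gg\rho^{9/10}$. The integral of $1/w$ over the part of the $3K$-neighbourhood
of $\Sigma$ with $|\xi|\leqslant4\rho$ is $\lesssim K$. So these points
contribute $\lesssim K\rho^{-9/10}$.

The other points are within $2K$ of some $\nu^\perp$ and have
$|t|\ll\rho^{9/10}$, $r\geqslant\rho/4$. By the choice of the frame there are no
such points if $d=2$. If $d=3$, the function $\lu\xi,\nu\ru$ on a circle
$t,r=\mathrm{const}$ is a shifted cosine of amplitude $\gg\rho K^{-3}$. The
points in question therefore fill a fraction $O(K^2\rho^{-1/2})$ of the circle,
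and contribute $\lesssim K^2\rho^{-1/2}$. Summing over $n$ we get
$\lesssim K^3\rho^{-1/2}\leqslant K^{-2\sigma}$.
\end{proof}

\begin{lem}\label{l:av}
Let $X$ be a sector with direction $y$, let $A(k)$ be a $C^1$ family of
operators in $\ell_2(X)$, and let $\de>0$, $0<h\leqslant\rho$. Then
\[
\de\int_{\Omd}\|A(H_X-\la-i\de)^{-1}\|_2^2\,dk\ll
\frac1h\int_{\mathcal K}\Big(\|A\|_2^2+\frac{h^2}{\rho^2}\|\partial_yA\|_2^2\Big)dk.
\]
The same holds with $H_0$ in place of $H_X$.
\end{lem}

\begin{proof}
Fix $k\in\mathcal K$ and $u\in\ell_2(X)$. In the half-disc $|t|\leqslant2$,
$\im t\geqslant0$, the matrix polynomial $H_X(k+ty)$ has imaginary part
$\geqslant c\rho\im t$. Hence
\[
\Phi(t):=-\im\lu(H_X(k+ty)-\la+i\de)^{-1}u,u\ru
\]
is harmonic and non-negative there, and $\Phi(i)\ll\|u\|^2/\rho$. The Poisson
kernel of the half-disc at the point $i$ is bounded below on $[0,1]$, so
$\int_0^1\Phi\,dt\ll\|u\|^2/\rho$. For real $t$ we have
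$\Phi(t)=\de\|G(t)^*u\|^2$, where $G(t):=(H_X(k+ty)-\la-i\de)^{-1}$. Thus every
constant matrix $A_0$ satisfies
\[
\de\int_0^1\|A_0G(t)\|_2^2\,dt\ll\|A_0\|_2^2/\rho.
\]
Let $\ell:=h/\rho$ and write $A(t)$ for $A(k+ty)$. For $t\in[0,\ell]$,
\[
\|A(t)G(t)\|_2^2\leqslant\frac2\ell\int_0^\ell
\big(\|A(\tau)G(t)\|_2^2+\ell^2\|A'(\tau)G(t)\|_2^2\big)d\tau.
\]
Integrating in $t$ and using the previous bound, we get the required inequality
on a segment of length $\ell$. It remains to cover each chord of $\Omd$ parallel
to $y$ by consecutive segments and to integrate over the chords.
\end{proof}

Put $\tilde w:=((H'-\la)^2+\eta^2)^{1/2}$. The next lemma replaces $w$ by
$\tilde w$ at a logarithmic cost. A loss of a fixed power of $K$ would not allow
us to take $\sigma$ arbitrarily small.

\begin{lem}\label{l:tr}
$\int_{\Omd}\|w^{1/2}\tilde w^{-1/2}\|^2\,dk\lesssim1$.
\end{lem}

\begin{proof}
Let $\de$ and $h$ run over the numbers $\eta,2\eta,4\eta,\dots,h_*$, where
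$h_*\asymp\rho^{1/2}$. From $\|wu\|\leqslant\|\tilde wu\|+v\|u\|$ and the
operator monotonicity of the square root we get $w\leqslant2(\tilde w+v)$. So
$w^{1/2}\tilde w^{-1/2}$ is bounded by $2$ on the spectral subspace
$\tilde w\geqslant h_*/8$. This subspace contains the whole block outside the
sectors. From now on we work in a single sector $X$.

For $\de<h_*/8$ let $\Pi_\de$ be the spectral projection on
$\de\leqslant\tilde w<2\de$. Let $Q_h$ be the projection on $h\leqslant w<2h$ if
$h<h_*$, and on $w\geqslant h_*$ if $h=h_*$. There are $O(\log^2\rho)$ pairs
$(\de,h)$, so it is enough to show that
\begin{equation}\label{dyadic}
\int_{\Omd}\|w^{1/2}Q_h\Pi_\de\|^2\,dk\lesssim\de.
\end{equation}
This is obvious for $h\leqslant8\de$. Let $h\geqslant16\de$, and let $G$, $G_0$
be the resolvents of $H_X$, $H_0$ at $\la+ih$. Define
\[
A:=h^{3/2}(G-G_0)\ \text{ if }h<h_*,\qquad
A:=hw_h^{1/2}(G-G_0)\ \text{ if }h=h_*.
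\]
If $H_X\psi=(\la+\mu)\psi$ with $|\mu|<2\de$, then
\[
(G-G_0)\psi=\frac{e-\mu}{(\mu-ih)(e-ih)}\,\psi.
\]
On the range of $Q_h$ this multiplier has modulus $\gg1/h$. Summing over
eigenvectors, we find
\begin{equation}\label{QA}
\|w^{1/2}Q_h\Pi_\de\|_2\ll\|A\Pi_\de\|_2\ll\de\|A(H_X-\la-i\de)^{-1}\|_2.
\end{equation}

Let $B:=w_h^{-1/2}U'w_h^{-1/2}$. We claim that
\begin{equation}\label{Abound}
\|A\|_2+(h/\rho)\|\partial_yA\|_2\ll h^{1/2}\|B\|_2.
\end{equation}
With the unitary operator $\Xi:=(e-ih)/w_h$ we have
\[
G-G_0=w_h^{-1/2}\big((\Xi+B)^{-1}-\Xi^{-1}\big)w_h^{-1/2}.
\]
This bounds $\|A\|_2$ when $\|B\|\leqslant1/2$, which is always the case for
$h=h_*$. In general we split $B=B_1+B_2$ spectrally, with
$\|B_1\|\leqslant1/2$ and $\operatorname{rank}B_2\leqslant4\|B\|_2^2$. The part
$B_1$ is treated as before. Adding the self-adjoint perturbation
$w_h^{1/2}B_2w_h^{1/2}$ changes the resolvent by an operator of norm at most
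$2/h$ and of rank at most $4\|B\|_2^2$. Hence $\|G-G_0\|_2\leqslant6\|B\|_2/h$,
as required. Next, $\dot H:=\partial_yH_X$ is diagonal with norm $O(\rho)$, and
\[
\partial_y(G-G_0)=-(G-G_0)\dot HG-G_0\dot H(G-G_0).
\]
Since also $|\partial_yw_h|\ll\rho$, we obtain
$\|\partial_yA\|_2\ll(\rho/h)\|A\|_2$. This proves \eqref{Abound}.

Now \eqref{dyadic} follows from \eqref{QA}, \eqref{Abound}, Lemma~\ref{l:av}
and the first bound of Lemma~\ref{l:HS}, because $w_h\geqslant w$.
\end{proof}

Let $R$, $R'$, $R_0$ be the resolvents of $H(k)$, $H'(k)$, $H_0(k)$ at
$\la+i\eta$.

\begin{lem}\label{l:res}
For all $k\in\Omd$ outside a set of volume $O(\rho^{-c})$ we have
$\eta\|R-R_0\|\ll\rho^{-c}$.
\end{lem}

\begin{proof}
By Lemmata~\ref{l:HS}, \ref{l:tr} and Chebyshev's inequality, outside such a set
\[
\|w^{1/2}\tilde w^{-1/2}\|^2\leqslant K^{\sigma/4},\qquad
\|w^{-1/2}(V-U')w^{-1/2}\|\leqslant K^{-\sigma/2}.
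\]
Then $\tilde B:=\tilde w^{-1/2}(V-U')\tilde w^{-1/2}$ has norm at most
$K^{-\sigma/4}$. In the sense of forms,
$H-\la-i\eta=\tilde w^{1/2}(\tilde\Xi+\tilde B)\tilde w^{1/2}$ with a unitary
$\tilde\Xi$. Hence $\eta\|R-R'\|\ll K^{-\sigma/4}$.

It remains to compare $R'$ with $R_0$. Write $e_n:=e(n+k)$, and fix $C_0$ so
that $|e_n|\geqslant\rho$ whenever $||n|-\rho|>C_0$. We call these $n$
\emph{far}. Any other $n$ is \emph{good} if its distance to $\Sigma$ exceeds
$3K$ and $|\lu n,q\ru|\geqslant\rho^{9/10}$ for all $q\in\Gamma$ with
$0<|q|\leqslant2K$; otherwise it is \emph{bad}. Let $P_f$, $P_g$, $P_b$ be the
corresponding projections.

First, $\eta\|(R'-R_0)P_f\|=\eta\|R'U'R_0P_f\|\leqslant v/\rho$. Second, $P_b$
has rank $O(K^3\rho^{d-11/10})$. Lemma~\ref{l:av} with $A=P_b$ and $h=\rho$
gives
\[
\eta^2\int_{\Omd}\big(\|R'P_b\|_2^2+\|R_0P_b\|_2^2\big)dk\ll K^3\rho^{-1/10},
\]
and Chebyshev's inequality applies again.

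Third, define matrices $\Psi_1$, $\Psi_2$ whose only non-zero entries are
\[
(\Psi_1)_{mn}:=\frac{U_{m-n}}{e_n-e_m},\qquad
(\Psi_2)_{mn}:=\frac{(U\Psi_1)_{mn}}{e_n-e_m},
\]
where $n$ is good and $0<|m-n|\leqslant2K$. By the Schur test,
$\|\Psi_j\|\ll(v\rho^{-9/10})^j$. For $S:=P_g+\Psi_1+\Psi_2$ the operator
$H'S-SH_0$ is the sum of $U'\Psi_2$ and the diagonal part of $U\Psi_1$. The
entries of the latter are $\sum_q|U_q|^2/(e_n-e_{n+q})$. Combining the terms $q$
and $-q$ shows that they are $O(K^3\rho^{-9/5})$. So
$\|H'S-SH_0\|\ll K^6\rho^{-9/5}$. The identity
$SR_0-R'S=R'(H'S-SH_0)R_0$ now gives $\eta\|(R'-R_0)P_g\|\ll\rho^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key} for $d\leqslant3$]
Take $\phi=0$, and let $\mathcal E$ be the exceptional set of
Lemma~\ref{l:res}. By the Stone--Weierstrass theorem, every fixed
$\varphi\in C_c(\R)$ satisfies
\[
\big\|\varphi\big((H(\xi)-\la)/\eta\big)-\varphi\big((H_0(\xi)-\la)/\eta\big)\big\|=o(1).
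\]
If $\varphi=1$ on $[-1,1]$ and $\varphi=0$ outside $[-30,30]$, then by
\eqref{simple} the second operator is the projection on $\de_0$. Taking
$\varphi$ supported in $[-2,2]$, we find an eigenvalue within $2\eta$ of $\la$.
Taking $\varphi=1$ on $[-20,20]$, we see that every normalized eigenvector with
eigenvalue within $20\eta$ of $\la$ has $|\lu\psi,\de_0\ru|=1-o(1)$. No two such
vectors are orthogonal.
\end{proof}

\section{Fibre operators in higher dimensions}

Let $d\geqslant4$. We now put
\[
K:=\rho^{2/(2d+3)},\qquad L:=K\log^2\rho,\qquad v:=1+\sum|V_n|<\infty.
\]
Again $U$ is the part of $V$ with frequencies $|n|\leqslant K$, and
$H_U:=H_0+U$. Since $s-d/2>(d-2)(d+3/2)$, we have
\begin{equation}\label{small}
\|V-U\|\ll K^{d/2-s}=o(\eta),\qquad L^{d+1}\ll\rho^{1-c}.
\end{equation}

The following lemma is a discrete form of the confinement argument for convex
Hamiltonians in Nekhoroshev theory; compare \cite{Po}.

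\begin{lem}\label{l:chain}
Let $\xi_0,\dots,\xi_m$ satisfy $|e(\xi_i)|\leqslant10v$, and let all steps
$\xi_{i+1}-\xi_i$ belong to $\Gamma$ and have length at most $3L$. Then
$|\xi_m-\xi_0|\ll L^{d+1}$.
\end{lem}

\begin{proof}
Let $q_1,q_2,\dots$ be, in order, the steps which are not in the span of the
preceding ones. Put $\Theta_r:=q_1\wedge\dots\wedge q_r$, so that
$1\ll|\Theta_r|\ll L^r$. Let $P_r$ be the orthogonal projection on the span of
$q_1,\dots,q_r$. The interior product satisfies
$|\iota_\xi\Theta_r|=|P_r\xi|\,|\Theta_r|$.

We show by induction on $r$ that $|\iota_{\xi_i}\Theta_r|\ll L^{r+1}$ for all
points visited before the step $q_{r+1}$. For $r=0$ there is nothing to prove.
The vector $\xi_i-P_r\xi_i$ is the same for all these points, so $|P_r\xi_i|^2$
varies by at most $20v$. It therefore suffices to consider the point $\xi$ from
which the step $q_r$ starts. There $|\lu\xi,q_r\ru|\ll L^2$, and
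\[
|\iota_\xi\Theta_r|\leqslant|\iota_\xi\Theta_{r-1}|\,|q_r|
+|\Theta_{r-1}|\,|\lu\xi,q_r\ru|\ll L^{r+1}.
\]
For the last $r$ we have $\xi_m-\xi_0=P_r\xi_m-P_r\xi_0$, and $r\leqslant d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key} for $d\geqslant4$]
Put
\[
p(\xi):=L^{-2}\min\{|\lu\xi,n\ru|:\ n\in\Gamma,\ 0<|n|\leqslant3L\}.
\]
The directions of the points with $|\xi|\asymp\rho$ and $p(\xi)\leqslant8$ have
measure
\begin{equation}\label{baddir}
\ll\sum_{0<|n|\leqslant3L}\frac{L^2}{\rho|n|}\ll\frac{L^{d+1}}\rho\ll\rho^{-c}.
\end{equation}
If $p(\xi)>5$, then $|e(\xi+n)-e(\xi)|\geqslant L^2$ for $0<|n|\leqslant3L$. So
the restriction of $H_U(\xi)$ to $\{|n|\leqslant L\}$ has exactly one eigenvalue
$|\xi|^2+\phi_0(\xi)$ within $L^2/2$ of $|\xi|^2$. Its normalized eigenvector
can be chosen as $u=\de_0+O(L^{-2})$. Hence
\[
\phi_0=(Uu)_0/u_0=O(L^{-2}),\qquad
\nabla\phi_0=2\sum_n n|u_n|^2=O(L^{-3}).
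\]
Let $\phi:=\chi(p)\phi_0$, where $\chi$ is smooth, vanishes on $(-\infty,11/2]$
and equals $1$ on $[6,\infty)$. The Lipschitz constant of $\phi$ is $O(L^{-3})$.

Cover $\Omd$ by a grid of cubes of side $\asymp1/\rho$, so small that $e(n+k)$
varies by at most $1$ on a cube if $|n|\leqslant3\rho$. Fix a cube with centre
$k_0$, and let
\[
X:=\{n\in\Gamma:\ |e(n+k_0)|\leqslant10v\}.
\]
Split $X$ into \emph{clusters}, that is, connected components with respect to
steps of length at most $3L$. For a cluster $C$ let $H_C(k)$ be the restriction
of $H_U(k)$ to the $L$-neighbourhood of $C$. These neighbourhoods are more than
$K$ apart, so $\tilde H:=\bigoplus H_C$ is the restriction of $H_U$ to their
union.

Let $k$ be in the cube, and let $\psi$ be a normalized eigenvector of $H_U(k)$
or of $\tilde H(k)$ with eigenvalue within $1$ of $\la$. Outside $X$ we have
$|\psi_n|\leqslant|(U\psi)_n|/(8v)$. By iteration, the part of $\psi$ at
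distance more than $jK$ from $X$ has norm at most $8^{-j}$. Since
$L/K=\log^2\rho$, restriction and extension by zero turn such eigenvectors of
either operator into approximate eigenvectors of the other, with error
$O(\rho^{-\infty})$.

Call a cluster \emph{good} if it contains a point $n$ with
$p(n+k_0)\geqslant7$. Then $C=\{n\}$, and the only possible eigenvalue of
$H_C(k)$ within $1$ of $\la$ is $f(n+k)$.

Let $C$ be any other cluster. A vector $u$ vanishing on $C$ satisfies
$\|(H_C(k_0)-\la)u\|\geqslant9\|u\|$. So at most $\#C$ of the ordered
eigenvalues of $H_C$ come within $1$ of $\la$ anywhere in the cube. By
Lemma~\ref{l:chain} and \eqref{small}, the diameter of $C$ is $o(\rho)$. Hence
all these eigenvalues increase at a rate at least $\rho$ when $k$ moves in the
direction of a fixed point of $C$. Thus $H_C(k)$ has an eigenvalue within
$30\eta$ of $\la$ only on a fraction $O(\eta\,\#C)$ of the cube. We put these
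$k$ into $\mathcal E$. Summed over clusters and cubes, their volume is
\[
\ll\eta\vol\{\xi:\ |e(\xi)|\leqslant11v,\ p(\xi)\leqslant8\}\ll\rho^{-c}
\]
by \eqref{baddir}. We also put into $\mathcal E$ all $k$ congruent to a point
$\xi$ with $|f(\xi)-\la|\leqslant\eta$ and $p(\xi)\leqslant8$. By
\eqref{baddir} they too have volume $O(\rho^{-c})$.

Now let $\xi=n+k$ satisfy \eqref{simple}, with $k\notin\mathcal E$. Then $\{n\}$
is a good cluster, and $f(\xi)$ is the only eigenvalue of $\tilde H(k)$ within
$30\eta$ of $\la$. Its eigenvector is $\de_n+O(L^{-2})$. By the correspondence
of eigenvectors, $H_U(k)$ has exactly one eigenvalue within $25\eta$ of $\la$.
It equals $f(\xi)+o(\eta)$, and its eigenvector is $\de_n+o(1)$. By
\eqref{small}, adding $V-U$ changes the eigenvalues by $o(\eta)$ and this
eigenvector by $o(1)$.
\end{proof}

\section{Regular points on most rays}

Here $d\geqslant2$ is arbitrary, $f$ is as in Proposition~\ref{p:key}, and
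\[
\mathcal S:=\{\xi:\ |f(\xi)-\la|\leqslant\eta\}.
\]
Every ray from the origin meets $\mathcal S$ in an interval of length
$\asymp\eta/\rho$, so $\vol\mathcal S\asymp\theta$. The first lemma is a version
of the volume estimates in \cite[Section~8]{P}.

\begin{lem}\label{l:conj}
The points of $\mathcal S$ which violate \eqref{simple} have volume
$O(\theta^{3/2})$.
\end{lem}

\begin{proof}
Put $r_0:=\theta^{1/2}$. Among the balls of radius $r_0$ centred at the points
of $\frac12\Gamma$, only $O(\rho^{d-1})$ meet $\mathcal S$, each in a set of
volume $O(r_0^{d-1}\eta/\rho)$. We discard these balls, at the cost of a volume
$O(\theta r_0)$.

Fix $n\neq0$, and consider the remaining $\xi\in\mathcal S$ with
$|f(\xi+n)-\la|\leqslant30\eta$. Necessarily $|n|\leqslant2\rho+1$. Let $t,r$ be
the cylindrical coordinates of $\xi+n/2$ with respect to the axis $\R n$. Then
\begin{align*}
f(\xi+n)-f(\xi)&=2|n|t+\phi_-,\\
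f(\xi+n)+f(\xi)&=2t^2+2r^2+|n|^2/2+\phi_+,
\end{align*}
where $\phi_\pm$ are bounded and have Lipschitz constants $O(\rho^{-c})$. It
follows that $|t|\ll1/|n|$ and $r^2=\la-|n|^2/4+O(1)$. Together with
$t^2+r^2\geqslant r_0^2$ this gives $r\geqslant r_0/2$.

Two such points in the same half-plane bounded by the axis satisfy
\[
|n|\,|t-t'|\ll\eta+\rho^{-c}|r-r'|,\qquad
|r^2-r'^2|\ll\eta+\rho^{-c}|r-r'|.
\]
As $\rho^{-c}=o(r_0)$, we get $|r^2-r'^2|\ll\eta$ and $|t-t'|\ll\eta/|n|$. The
volume of our set is therefore $\ll\eta^2|n|^{-1}\sup r^{d-3}$.

If $d\geqslant3$, the sum over $n$ is $O(\eta^2\rho^{2d-4})=O(\theta^2)$. Let
$d=2$. The $O(\rho)$ points with $||n|-2\rho|\leqslant1$ contribute
$O(\theta^2/r_0)$. For $1\leqslant j\leqslant2\rho$, the points with
$j\leqslant2\rho-|n|<j+1$ have $\sum|n|^{-1}\ll1$ and $r\gg\sqrt{\rho j}$.
Summing over $j$ gives $O(\theta^2)$.
\end{proof}

\begin{lem}\label{l:ray}
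Let $\xi\in\mathcal S$ satisfy the conclusion of Proposition~\ref{p:key}, and
let $y:=\xi/|\xi|$. If $\alpha$ is fixed and $\rho$ is large, there is $t$ with
$|t|\leqslant2\eta/\rho$ such that $\xi+ty$ is $\alpha$-regular and
$F(\xi+ty)=\la$.
\end{lem}

\begin{proof}
Let $\la_j(\xi)$ be the isolated eigenvalue and $\psi$ its eigenvector. By
\eqref{basic}, $\|D(\xi)\psi\|^2\leqslant(1+o(1))\la$, while the component $n=0$
alone contributes $(1-o(1))\la$. Hence
$\|(\lu D(\xi),y\ru-\rho)\psi\|=o(\rho)$. For $|t|\leqslant2\eta/\rho$ this
gives
\[
\big\|\big(H(\xi+ty)-\la_j(\xi)-2t\rho\big)\psi\big\|=o(\eta).
\]
By \eqref{basic}, the eigenvalues near $\la$ move by at most $5\eta$. So
$\la_j(\xi+ty)$ stays within $7\eta$ of $\la$, and all other eigenvalues stay at
distance at least $15\eta$ from $\la$. Consequently the eigenvector remains
$o(1)$-close to $\psi$, and
\[
\la_j(\xi+ty)=\la_j(\xi)+2t\rho+o(\eta).
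\]
This continuous function of $t$ takes values on both sides of $\la$.
\end{proof}

\section{Proof of Theorem~\ref{t:pos}}\label{s:pos}

Two different points satisfying \eqref{simple} cannot be congruent modulo
$\Gamma$. So those of them which lie in $\mathcal E+\Gamma$ have volume at most
$\vol\mathcal E=o(\theta)$. By Lemma~\ref{l:conj}, Proposition~\ref{p:key}
therefore applies to all of $\mathcal S$ except a set of volume $o(\theta)$.
Such a set can contain the whole intersection of a ray with $\mathcal S$ only
for a set of directions of measure $o(1)$. Lemma~\ref{l:ray} now proves (ii).

To deduce (i) we integrate along rays, as in \cite{MPP}. Since $g_0$ is
non-decreasing, it is enough to consider $\ep\leqslant1$. Fix $\alpha$, and let
$\mathcal R$ be the set of $\alpha$-regular points with
$|\xi|\geqslant\rho-1$ and $\la\leqslant F(\xi)<\la+\ep$. For a unit vector $y$
let $\mathcal R_y$ be the intersection of $\mathcal R$ with the ray through $y$,
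and let $|\cdot|_1$ denote one-dimensional measure. By (ii), applied to every
energy in $[\la,\la+\ep)$, and by Fubini's theorem,
\[
\int_{S^{d-1}}|F(\mathcal R_y)|_1\,dy\geqslant\ep(\omega_d-o(1)).
\]
By \eqref{basic}, $|F(\mathcal R_y)|_1\leqslant(2+o(1))\rho|\mathcal R_y|_1$.
Therefore
\begin{equation}\label{volR}
\vol\mathcal R\geqslant(\rho-1)^{d-1}\int_{S^{d-1}}|\mathcal R_y|_1\,dy
\geqslant(2\pi)^d\ep g_0(\la)(1-o(1)).
\end{equation}
Since $\alpha<1/2$, different $\alpha$-regular points of $k+\Gamma$ correspond
to different eigenvectors of $H(k)$. Hence
$N(\la+\ep)-N(\la)\geqslant(2\pi)^{-d}\vol\mathcal R$, which proves (i).

Finally, sum \eqref{volR} over unit intervals of energy and compare the result
with the Weyl law in \eqref{basic}. We see that
$\max_n|\psi_j(k)_n|^2>1-\alpha$ for a proportion $1-o(1)$ of the pairs $(j,k)$
with $j\leqslant J$. As $\alpha$ is arbitrary, $M_J\to1$. \qed

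\section{Proof of Theorem~\ref{t:neg}}\label{s:neg}

Fix $V$, $k$ and $a\in(0,1)$. In this section $H$ denotes the random fibre
operator with potential $V+W$, and $\rho$ is a large parameter. Unless stated
otherwise, constants are deterministic and may depend on $a$. Let $\la\in\R$ and
$0<h\leqslant(2\rho)^{-\beta}$. Put
\[
X:=(H-\la)/h,\qquad A:=(1+X^2)^{-1},\qquad B:=X(1+X^2)^{-1}.
\]
Then $(X-i)^{-1}=B+iA$ and $A^2+B^2=A\leqslant1$. We introduce the random set
\[
Y(\la,h):=\big\{n\in\Gamma:\ |n|\leqslant\rho,\ A_{nn}\geqslant a/2,\
\|B\de_n\|\leqslant a/4\big\}.
\]
It consists of plane waves whose spectral measure looks, on the scale $h$, like
an isolated atom at $\la$. The idea is that two such waves can be mixed by a
small change of a single Fourier coefficient, whereas one wave cannot be mixed
with many others.

\begin{lem}\label{l:pairs}
$\int_\R\mathbb E\,(\#Y(\la,h))^2\,d\la\ll h\rho^d$.
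\end{lem}

\begin{proof}
Let $T_q$ be the shift $\de_n\mapsto\de_{n+q}$, and put
$\mathcal D(Z):=AZA-BZB$. If a bounded self-adjoint operator $Z$ is added to
$X$, the resolvent identity shows that $B$ becomes an operator $B'$ with
\begin{equation}\label{taylor}
\|B'-B-\mathcal D(Z)\|\leqslant\|Z\|^2.
\end{equation}
Define $u_n:=T_{-n}A\de_n$ and $u_n':=T_{-n}B\de_n$. Then
\[
G_{nm}:=\lu\mathcal D(T_{m-n})\de_n,\de_m\ru=\lu u_n,u_m\ru-\lu u'_n,u'_m\ru,
\]
and $|G_{nm}|\leqslant1$, because $\|u_n\|^2+\|u_n'\|^2\leqslant1$. Write
$Y=Y(\la,h)$. Since $\lu u_n,\de_0\ru=A_{nn}$, we have
\[
\sum_{n,m\in Y}G_{nm}=\Big\|\sum_{n\in Y}u_n\Big\|^2-\Big\|\sum_{n\in Y}u'_n\Big\|^2
\geqslant\Big(\frac{a^2}4-\frac{a^2}{16}\Big)(\#Y)^2.
\]
It follows that
\begin{equation}\label{many}
\#\{(n,m)\in Y^2:\ |G_{nm}|\geqslant a^2/8\}\geqslant\frac{a^2}{16}(\#Y)^2.
\end{equation}

Next we fix $n\ne m$ with $|n|,|m|\leqslant\rho$ and show that
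\begin{equation}\label{resample}
\mathbb P\big(|G_{nm}|\geqslant a^2/8\big)\ll\mathbb E|B_{mn}|^2.
\end{equation}
Let $q:=m-n$, and let $x_1$, $x_2$ be the real and imaginary parts of $z_q$ in
\eqref{noise}. They enter $H$ through the term $|q|^{-\beta}(x_1Z_1+x_2Z_2)$,
where
\[
Z_1:=T_q+T_{-q},\qquad Z_2:=i(T_q-T_{-q}).
\]
Put $\tau:=a^2/64$ and $\ell:=\tau h|q|^\beta\leqslant1$. For $j=1,2$ let
$B^{(j)}$ be obtained from $B$ by replacing $x_j$ with
$x_j-\ell\operatorname{sgn}x_j$. This changes $X$ by $\pm\tau Z_j$. The law of
the new variable is at most twice the uniform law on $[-1,1]$, so
\[
\mathbb E|B^{(j)}_{mn}|^2\leqslant2\,\mathbb E|B_{mn}|^2.
\]
Suppose that $|G_{nm}|\geqslant a^2/8$. As $2T_q=Z_1-iZ_2$, we have
$|\mathcal D(Z_j)_{mn}|\geqslant a^2/8$ for at least one $j$. For this $j$,
\eqref{taylor} gives
\[
|B^{(j)}_{mn}-B_{mn}|\geqslant\tau a^2/8-4\tau^2=\tau a^2/16.
\]
So on this event $|B_{mn}|^2+|B^{(1)}_{mn}|^2+|B^{(2)}_{mn}|^2\gg1$. Taking
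expectations, we obtain \eqref{resample}.

In \eqref{many} the diagonal pairs number at most
$\#Y\leqslant(2/a)\sum_{|n|\leqslant\rho}A_{nn}$. For the other pairs we use
\eqref{resample} and the inequality
$\sum_m|B_{mn}|^2=\|B\de_n\|^2\leqslant A_{nn}$. This yields
\[
\mathbb E\,(\#Y)^2\ll\mathbb E\sum_{|n|\leqslant\rho}A_{nn}.
\]
By the spectral theorem $\int_\R A_{nn}\,d\la=\pi h$, and the lemma follows.
\end{proof}

Let $\mathcal N(\rho)$ be the number of $n\in\Gamma$, $|n|\leqslant\rho$, such
that the spectral measure of $H$ at $\de_n$ has an atom of mass at least $a$.

\begin{lem}\label{l:atoms}
If $\gamma<(d-2-\beta)/(2d)$, then almost surely
$\mathcal N(\rho)=O(\rho^{d(1-\gamma)})$.
\end{lem}

\begin{proof}
Let $\mathcal J:=[-4\rho^2/a,4\rho^2/a]$. Put $h_j:=2^{-j}(2\rho)^{-\beta}$ for
$1\leqslant j\leqslant j_0:=\lceil200/a^2\rceil$, and
\[
\mathcal Z(\rho):=\sum_{j=1}^{j_0}\frac1{h_j}\int_{\mathcal J}\#Y(\la,h_j)\,d\la.
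\]
By Lemma~\ref{l:pairs} and the Cauchy--Schwarz inequality,
\begin{equation}\label{EZ}
\mathbb E\,\mathcal Z(\rho)\ll\sum_{j=1}^{j_0}h_j^{-1}\rho\,(h_j\rho^d)^{1/2}
\ll\rho^{d-(d-2-\beta)/2}.
\end{equation}
We claim that almost surely $\mathcal N(\rho)\leqslant(4/a)\mathcal Z(\rho)$ for
all large $\rho$.

Almost surely $V+W$ satisfies \eqref{form}, so $H\geqslant-\rho^2$ for large
$\rho$. Suppose that $|n|\leqslant\rho$ and that the spectral measure at $\de_n$
has an atom of mass at least $a$ at the point $E$. The mean of this measure is
$|n+k|^2+V_0\leqslant2\rho^2$. By Markov's inequality,
$-\rho^2\leqslant E\leqslant3\rho^2/a$.

The function $b(x):=x/(1+x^2)$ satisfies $|b(x)|\leqslant\min(|x|,1/|x|)$. Hence
$\sum_{j\in\mathbb Z}b(2^jx)^2\leqslant8/3$ for all real $x$, and there is
$j\leqslant j_0$ with
\[
\big\|b\big((H-E)/h_j\big)\de_n\big\|^2\leqslant\frac8{3j_0}\leqslant\frac{a^2}{64}.
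\]
Take $h=h_j$ and $|\la-E|\leqslant ah_j/8$. The function $b$ is $1$-Lipschitz,
so $\|B\de_n\|\leqslant a/4$. The atom gives $A_{nn}\geqslant a/2$. Thus
$n\in Y(\la,h_j)$ for all $\la$ in a subinterval of $\mathcal J$ of length
$ah_j/4$. This proves the claim.

By \eqref{EZ}, Markov's inequality and the Borel--Cantelli lemma, almost surely
$\mathcal Z(\rho)\leqslant\rho^{d(1-\gamma)}$ for all large $\rho$ which are
powers of $2$. Since $\mathcal N$ is non-decreasing, the lemma follows.
\end{proof}

We can now prove \eqref{deloc}; from here on the constants may depend on $W$.
Suppose that $j\leqslant J$ and $|\psi_j(k)_n|^2\geqslant a$. By \eqref{basic},
\[
a|n+k|^2\leqslant\|D(k)\psi_j\|^2\ll J^{2/d}.
\]
So $n$ is counted by $\mathcal N(CJ^{1/d})$ for a suitable $C$. By Parseval's
identity, each $n$ arises from at most $1/a$ indices $j$. Lemma~\ref{l:atoms}
therefore gives \eqref{deloc}, for all eigenbases at once. It suffices to let
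$a$ run through a sequence tending to zero.

By Fubini's theorem, for almost every $W$ the bound \eqref{deloc}, with some
$\gamma>0$, holds for almost every $k$ and all $a$. For these $k$,
\[
\frac1J\sum_{j\leqslant J}\max_n|\psi_j(k)_n|^2\to0.
\]
Dominated convergence gives $M_J\to0$. \qed

\end{document}
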